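\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\title{Small-time global exact controllability of the 1d compressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that boundary controls can drive the 1d barotropic compressible Navier--Stokes system from any initial state without vacuum exactly to any smooth trajectory, including the state of rest, in arbitrarily small time. Thus the minimal time of the linearized system does not exist for the nonlinear one. The proof removes the initial gas and then deposits the target gas in many small packets, which are moved by the viscous stress of a nearly massless buffer.
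\end{abstract}

\section{Introduction}
This article concerns the boundary control of a viscous barotropic gas in an interval,
\begin{equation}\label{ns}
\left\{\begin{aligned}
&\rho_t+(\rho u)_x=0,\\
&(\rho u)_t+(\rho u^2+p(\rho))_x=\nu u_{xx},
\end{aligned}\right.\qquad (t,x)\in(0,T)\times(0,L).
\end{equation}
The unknowns are the density $\rho>0$ and the velocity $u$, and $\nu>0$ is a constant. On the pressure we assume only that
\begin{equation}\label{press}
p\in C^\infty((0,\infty)),\qquad p\ge0,\qquad p(0^+)=0 .
\end{equation}
This covers $p=\kappa\rho^\gamma$ for all $\kappa,\gamma>0$, as well as non-monotone laws. As in \cite{EGGP}, no boundary condition is written in \eqref{ns}. The controls are the traces of the solution, namely the velocity at both ends and the density wherever gas flows in.

We first recall the known results, which are local. Amosova \cite{Am} reached trajectories from data whose density already agrees with that of the target. Ervedoza, Glass, Guerrero and Puel \cite{EGGP} showed that a constant state $(\bar\rho,\bar u)$ with $\bar u\ne0$ can be reached from data close to it in $H^3\times H^3$, provided $T>L/|\bar u|$. Ervedoza and Savel \cite{ES} treated non-constant targets under a geometric condition, which asks the flow of the target to carry the particles out of the interval before time $T$. See \cite{EGG} for higher dimensions and \cite{KSV} for the local control of particle positions. For the linearized system such restrictions cannot be removed. It is not null controllable around a state of rest \cite{CRR}, nor around a moving state when $T<L/|\bar u|$ \cite{Ma}; see also \cite{BKL}.

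For incompressible fluids, small-time global controllability is now known under slip conditions \cite{CMS} and, very recently, under the no-slip condition \cite{LLWZ}. In one dimension the standard model points the other way: Guerrero and Imanuvilov \cite{GI} proved that the viscous Burgers equation is not globally null controllable in small time, even with controls at both ends. To our knowledge, it has been open whether \eqref{ns} is globally controllable in small time. It has even been open whether the minimal time of the linearized system persists for data close to the target.

We settle both questions. By a \emph{target} we mean a solution $(\bar\rho,\bar u)\in C^\infty([T',T]\times[0,L])$ of \eqref{ns} with $\bar\rho>0$, for some $T'<T$.

\begin{theorem}\label{main}
Assume \eqref{press}. Let $T>0$ and let $(\bar\rho,\bar u)$ be a target. For all $\rho_0,u_0\in C^\infty([0,L])$ with $\rho_0>0$, the system \eqref{ns} has a solution $(\rho,u)\in C^\infty([0,T]\times[0,L])$ with $\rho>0$ and
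\begin{equation}\label{goal}
(\rho,u)(0)=(\rho_0,u_0),\qquad (\rho,u)(T)=(\bar\rho,\bar u)(T).
\end{equation}
\end{theorem}

The initial data may also be discontinuous.

\begin{theorem}\label{rough}
With $p$, $T$ and the target as above, let $\rho_0>0$ satisfy $\rho_0,\rho_0^{-1}\in L^\infty$, and let $u_0\in L^2$. Then \eqref{ns} has a weak solution with $\rho,\rho^{-1}\in L^\infty$ and $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ which is smooth for $t\geq T/4$ and satisfies \eqref{goal}.
\end{theorem}

There is no smallness assumption and no condition on the flow of the target. In particular $\bar u=0$ is allowed. Every smooth state with positive density can be evolved for a short time, and the result is a target. Hence such a state can be approached in every $C^k$ norm in any time.

The proof follows the philosophy of Coron's return method \cite{Co}: we pass far from the target in order to replace all of the gas. Expelling the old gas is easy. The difficulty is to bring in a finite mass within a short time $\tau$ and to stop it in the right place, since the necessary momentum $O(1/\tau)$ normally produces strong compression. We split the mass into $N$ packets. Before each packet enters, the end of the gas already in place is stretched into a thin tail that reaches the boundary. The packet is attached to this tail and pushed in by a buffer of almost no mass. The buffer can do this because, for constant viscosity, a near vacuum transmits stress, an effect noted by Hoff and Serre \cite{HS}. The packet is then stopped by viscosity instead of pressure. The compression is of size $e^{C/\tau}$, but it is confined to a layer whose mass tends to zero as $N\to\infty$. This is the content of Lemma \ref{load}. Its proof uses the maximum principle for potentials of the velocity and for a time average of them, and it needs no regularity of the density in space. The remaining error is removed by a Carleman estimate, together with a fixed point on the density of the injected gas.

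The controls obtained in this way are very large, even for data close to the target. We make no claim about control from one end only, or about density-dependent viscosities.

Section \ref{secpre} sets up the potential formulation. Section \ref{secload} proves Lemma \ref{load}, and Section \ref{secflush} expels the initial gas. The two theorems are proved in Section \ref{secproof}. Two linear arguments are left to the Appendix.

\section{Preliminaries}\label{secpre}
Replacing $(x,u,\rho,p)$ by $(x/L,u/L,L^2\rho/\nu,p/\nu)$, we assume that $L=\nu=1$. Put $P(v)=p(1/v)$. Then $P\ge0$, $P(\infty)=0$, and $P$ is bounded on $[c,\infty)$ for each $c>0$. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[\frac12,\infty)$.

Let $m$ be the Lagrangian mass coordinate. We use the system
\begin{equation}\label{pot}
v_t=\Psi_{mm},\qquad z_t=P(v),\qquad v=e^{\Psi+z},
\end{equation}
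which is a form of the representation of Kazhikhov and Shelukhin \cite{KS}. The first equation may be replaced by
\begin{equation}\label{par}
\Psi_t-v^{-1}\Psi_{mm}=-P(v).
\end{equation}
A solution on $[t_0,t_1]\times J$ is a pair with $z\in C_tL^\infty_m$ and
$\Psi\in\W:=H^1_tL^2_m\cap L^2_tH^2_m\subset C_tH^1_m$.
Define the position $X$, up to a constant, by $X_m=v$ and $X_t=\Psi_m$. Set $\rho(t,X)=1/v$ and $u(t,X)=\Psi_m$. For a test function $\vartheta(t,x)$ supported in the region swept by $X$, write $\tilde\vartheta=\vartheta(t,X)$. The weak forms of the two equations in \eqref{ns} become
\[
\iint\tilde\vartheta_t\,dm\,dt=0,\qquad \iint(\Psi_m\tilde\vartheta_t-\Psi_t\tilde\vartheta_m)\,dm\,dt=0,
\]
and both hold. So we obtain a solution of \eqref{ns} in $[0,1]$ as long as the gas \emph{covers} $[0,1]$, that is, as long as $X<0$ at the left end of $J$ and $X>1$ at the right end.

We need solutions with discontinuous $v$, which go back to Hoff \cite{Ho} and others. The next proof freezes the rough coefficient in time and treats its variation as a perturbation, as Chen, Hu and Nguyen do in \cite{CHN}.

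\begin{lemma}\label{wp}
Let $J=(0,\ell)$, $\Psi(t_0)\in H^1$, $z(t_0)\in L^\infty$, and let $\gamma\in C^1$ satisfy $\gamma(t_0)=\Psi(t_0,\ell)$. Then \eqref{pot} with $\Psi_m(t,0)=0$ and $\Psi(t,\ell)=\gamma(t)$ has a unique local solution. It can be continued as long as $|\Psi|+|z|$ is bounded. Among solutions obeying a common such bound, bounded data give bounded solutions, and the solution depends continuously on the data.
\end{lemma}
\begin{proof}
Let $a$ be measurable and bounded between positive constants. If $w_t-aw_{mm}=f$ with homogeneous boundary conditions, then multiplication by $-w_{mm}$ gives
\begin{equation}\label{lin}
\sup_t\|w_m\|_{L^2}+\|w_{mm}\|_{L^2_{t,m}}+\|w_t\|_{L^2_{t,m}}\le C\big(\|w_m(t_0)\|_{L^2}+\|f\|_{L^2_{t,m}}\big).
\end{equation}
Solvability follows by the method of continuity. Given $\Psi$, solve the ordinary differential equation for $z$, and then solve
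\[
\Psi'_t-a_0\Psi'_{mm}=(v^{-1}-a_0)\Psi_{mm}-P(v),\qquad a_0=1/v(t_0),
\]
with the given data. Take a small ball around the solution with zero right-hand side, in the norm of \eqref{lin}. For short times, $\|v^{-1}-a_0\|_{L^\infty}$ and $\|\Psi_{mm}\|_{L^2}$ are small on this ball, so $\Psi\mapsto\Psi'$ is a contraction of it. If $|\Psi|+|z|$ is bounded, then \eqref{lin} applied to $\Psi-\gamma$ bounds $\Psi$ in $\W$, and the solution continues. Finally, the difference of two solutions solves a linear equation whose source is at most
$C(\|\Psi_1-\Psi_2\|_{H^1}+\|z_1-z_2\|_{L^\infty})(1+|\Psi_{2,mm}|)$.
Gronwall's lemma gives uniqueness and continuity.
\end{proof}

The following local version of a standard fact is proved in the Appendix.

\begin{lemma}\label{reg}
Let $(\Psi,z)$ solve \eqref{pot}, possibly with a smooth source added to the equation for $z$. Let $k\ge1$. If $\Psi(t_0)\in H^{k+1}_{\loc}$ and $z(t_0)\in H^k_{\loc}$ on an open interval, then $\Psi\in C([t_0,t_1];H^{k+1}_{\loc})$ on that interval.
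\end{lemma}

We also use the maximum principle for strong solutions \cite[Theorem 7.1]{Li}. In one space dimension it states the following. Let $a$ be as in \eqref{lin}, let $w$ be continuous on the closure of a bounded domain, and let $w_t,w_{mm}\in L^2$. If $w_t-aw_{mm}\ge0$, then $w$ attains its minimum on the parabolic boundary. The condition $w_m(t,0)=0$ will always be handled by even reflection.

The last lemma gives H\"older continuity in time without any upper bound on $\Psi$.

\begin{lemma}\label{hold}
Let $(\Psi,z)$ solve \eqref{pot} on $[t_0-r,t_0]\times[m_0-r,m_0+r]$, with $\Psi\ge-\Lambda$, $|z|\le\Lambda$ and $\int v\,dm\le\Lambda$. Then
\[
|\Psi(t_0,m_0)-\Psi(t_0-h,m_0)|\le C(\Lambda,r)\,h^{1/4},\qquad 0<h\le r/2 .
\]
\end{lemma}
\begin{proof}
The quantities $1/v$, $P(v)$ and $\int\Psi^2dm$ are bounded. Let $\eta$ be a cutoff which vanishes at the initial time and on the sides. Let $w=\Psi+\Lambda+1\ge1$. Since $(v(w-1))_t=ww_{mm}-vP$,
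\[
\frac{d}{dt}\int v(w-1)\eta^2+\int\eta^2w_m^2\le C+C\|\eta w\|_{L^\infty}\le C+\frac12\int\eta^2w_m^2 .
\]
Hence $\iint\eta^2\Psi_m^2\le C$. Next, multiplying $v\Psi_t-\Psi_{mm}=-vP$ by $\eta^4\Psi_t$ gives
\[
\frac{d}{dt}\int\eta^4\Psi_m^2+\int v\eta^4\Psi_t^2\le C+C\int\eta^2\Psi_m^2 .
\]
So $\Psi$ is locally bounded in $L^\infty_tH^1_m\cap C^{1/2}_tL^2_m$. The claim follows from $\|f\|_{L^\infty}^2\le C\|f\|_{L^2}\|f\|_{H^1}$.
\end{proof}

\section{The loading lemma and its proof}\label{secload}
Fix $C_0,M\ge1$. In this section the constants $C,C_1,C_2,\tau_0$ depend only on $C_0$, $M$ and $p$. We choose first $\tau\le\tau_0$, then a large integer $N$, and then a small $\eps>0$. For $0\le j\le N-1$ put
\[
\mu=M/N,\quad\Delta=\tau/N,\quad t_j=j\Delta,\quad c_j=(j+1)\mu,\quad r_j=c_j+\eps,
\]
with $t_N=\tau$, $c_{-1}=0$ and $\eps<\mu\le\frac12$. During the $j$-th cycle $[t_j,t_{j+1}]$ the gas consists of the \emph{load} $[0,c_j]$ and the \emph{buffer} $[c_j,r_j]$.

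A smooth pair $(\rho^\flat,u^\flat)$ on $[0,1]$ is called \emph{thin} if
\[
0<\rho^\flat\le C_0,\qquad\int_0^1\rho^\flat(1+|u^\flat|)\,dx\le\eps/4 .
\]
The state to be deposited is described by \emph{admissible data} $(\Phi,x_*,(z_j)_j)$. This means that $\Phi\in C^2([0,M+1])$, $z_j\in C([c_{j-1},r_j])$, and
\[
\Phi=0\ \text{on }[0,1],\qquad\|\Phi\|_{C^2}\le C_0,\qquad-C_0\le x_*\le-3,\qquad|z_j|\le C_0 .
\]
Let $Z=z_j$ on $(c_{j-1},c_j]$, and put
\[
X^0(m)=x_*+\int_0^me^{\Phi+Z},\qquad\widetilde X(t,m)=X^0(m)+t\Phi'(m).
\]
Fix $Y\geq2$ such that $|\widetilde X|\le Y-1$ on $[0,1]\times[0,M]$ for all admissible data. Set
\[
C_1=10Y+2,\qquad A=3C_1M/\tau,\qquad K=2Ye^{A+2}.
\]
We always take $X(t,0)=x_*$. We write $\varphi=\Psi-\Phi$, and on the load we define
\[
F(t,m)=\int_0^t\varphi(t',0)\,dt'+\int_0^m(X-\widetilde X)\,dm',\qquad\text{so that}\quad F_t=\varphi,\quad F_m=X-\widetilde X .
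\]
The construction has three parts.

\smallskip\noindent\emph{The cycles.} Let $F_j=F(t_j^+,c_j)$. On $[t_j,t_{j+1}]\times[0,r_j]$ we solve \eqref{pot} with
\begin{equation}\label{bc}
\Psi_m(t,0)=0,\qquad\varphi(t,r_j)=-F_jB_j(t)+\mu\Pi_j(t).
\end{equation}
Here $B_j,\Pi_j\geq0$ are fixed smooth functions of integral one. The first is supported in $(t_j,t_j+\Delta/2)$, with $B_j\le3/\Delta$. The second is supported in $(t_{j+1}-\mu^2,t_{j+1})$, with $\Pi_j\le2/\mu^2$. The supports are disjoint for large $N$. The first term in \eqref{bc} pushes the packet in, and the second stretches the tail.

\smallskip\noindent\emph{The restarts.} At time $t_{j+1}$, $j\le N-2$, we shall see that $X(t_{j+1}^-,b)=Y$ for a unique $b\in(0,c_j)$. Let $\check z=z(t_{j+1}^-)$ on $[0,c_j]$ and $\check z=z_{j+1}$ on $(c_j,r_{j+1}]$. The next cycle starts on $[0,r_{j+1}]$ from
\begin{equation}\label{cut}
\varphi^+=\chi\Big(\frac{m-b}{\eps}\Big)\varphi^-,\qquad v^+=e^{\Phi+\varphi^++\check z}+K\beta_{j+1},\qquad z^+=\log v^+-\Psi^+ .
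\end{equation}
Here $\beta_{j+1}\ge0$ is a fixed smooth function of integral one supported in $(c_{j+1},r_{j+1})$. Nothing changes on $[0,b]$, so the state in $0\le x\le1$ is not affected.

\smallskip\noindent\emph{The start.} Write the thin state in mass coordinates, on an interval $J^\flat\subset[c_0+\frac\eps2,c_0+\frac{3\eps}4]$ with left end $c_0+\frac\eps2$. Choose a smooth $\Psi(0)$ supported in $(c_0,r_0)$, with $|\Psi(0)|\le1$ and $\Psi_m(0)=u^\flat$ on $J^\flat$. Extend $1/\rho^\flat$ from $J^\flat$ to a smooth $v^\flat\ge1/(2C_0)$ on $[0,r_0]$. We arrange that its integral over $[c_0,c_0+\frac\eps2]$ is at most $1$, and that its integral to the right of $J^\flat$ lies in $[K,K+1]$. With $\chi_0=\chi((m-c_0)/\eps)$, put
\begin{equation}\label{start}
v(0)=\chi_0e^{z_0}+(1-\chi_0)v^\flat+\lambda\beta_0,\qquad z(0)=\log v(0)-\Psi(0).
\end{equation}
Here $\beta_0\geq0$ is smooth, has integral one and is supported in $(c_0,c_0+\frac\eps2)$. The number $\lambda$ is determined by $X(0,c_0+\frac\eps2)=0$. It lies in $[0,C_0]$ because $x_*\le-3$. The state in $0\le x\le 1$ is then $(\rho^\flat,u^\flat)$, and $F(0,\cdot)=0$.

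\begin{lemma}\label{load}
For each $\tau\le\tau_0$ there are $N$ and $\eps$ with the following property. For all thin states and all admissible data, the construction is defined on $[0,\tau]$, the gas covers $[0,1]$, and:
\begin{enumerate}
\item[(i)] $\|\Psi(\tau)-\Phi\|_{H^1(0,M/2)}\le C\sqrt\tau$ and $\|X(\tau)-X^0\|_{L^\infty(0,M/2)}\le C\tau$;
\item[(ii)] $\displaystyle\int_{t_j}^\tau\sup_{y\ge-C_0}P\big(e^{\Psi(t,m)+y}\big)\,dt\le C\tau$ for $0\le m\le r_j$;
\item[(iii)] for a fixed thin state, the solution on each cycle is bounded in $C_tH^1\times C_tL^\infty$ uniformly in the admissible data, and depends continuously on them.
\end{enumerate}
\end{lemma}

The estimates are organized by the \emph{age} of a particle,
\[
s(t,m)=t+3\Delta-\frac\Delta\mu\sqrt{m^2+\mu^2}.
\]
It is smooth, even and concave in $m$, with $|s_m|\le\tau/M$. In the $j$-th cycle,
\begin{equation}\label{age}
0\le s\le2\tau,\qquad t-\frac\tau Mm\le s\le3\Delta+\frac\Delta\mu(c_j-m).
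\end{equation}
The quantity $ve^{-\varphi}=e^{\Phi+z}$ increases in time. By \eqref{cut} and \eqref{start} we therefore always have
\begin{equation}\label{vlow}
v\ge c_*e^\varphi,\qquad c_*=e^{-2C_0-1}.
\end{equation}
Let $\Lambda(y)=C_0e^y/c_*+\sup\{P(v):v\ge c_*e^{-y}\}$. Put $\Lambda_0=\Lambda(1)$ and $\Lambda_1=\Lambda(A+1)$, and define
\[
d=\frac{\tau\Lambda_0}{8\Lambda_1}\le\frac\tau8,\qquad g(s)=\int_0^s\big(\Lambda_0+\Lambda_1e^{2-s'/d}\big)\,ds'.
\]
Note that $d$ and $g$ do not depend on $N$ or $\eps$, and that $\Lambda_0$ does not depend on $\tau$. The function $g$ is increasing and concave, and for small $\tau_0$,
\begin{equation}\label{g}
g'\ge\Lambda_0,\qquad g'\ge\Lambda_1\ \text{on }[0,2d],\qquad g\le3\Lambda_0\tau\le\tfrac12\ \text{on }[0,2\tau].
\end{equation}
By concavity, for \emph{every} coefficient $a>0$,
\begin{equation}\label{barrier}
(\partial_t-a\partial_m^2)s\ge1,\qquad(\partial_t-a\partial_m^2)g(s)\ge g'(s).
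\end{equation}
We call a time $t^*$ \emph{good} if the construction is defined up to $t^*$ and if, up to that time,
\begin{equation}\label{boot}
\varphi\ge-A-1\ \text{everywhere},\qquad\varphi\ge-1\ \text{where }s>d .
\end{equation}
In that case \eqref{vlow} and \eqref{g} give
\begin{equation}\label{source}
C_0/v+P(v)\le g'(s).
\end{equation}

\begin{proof}[Proof of Lemma \ref{load}]
The time $0$ is good. Suppose that all $t<t^*$ are good. By Lemma \ref{near} below, $\Psi$ and $z$ are bounded, so the solution extends to $t^*$, and $t^*$ is good by continuity. Lemmas \ref{near} and \ref{far} improve \eqref{boot} to $\varphi\ge-A-\frac12$ everywhere and $|\varphi|\le C\tau\le\frac12$ on $\{s\ge d\}$. These bounds survive a restart. Hence slightly later times are good, and so $\tau$ is good.

The gas covers $[0,1]$ by \eqref{phib}, and (i) is Lemma \ref{end}. For $y\ge-C_0$ we have $e^{\Psi+y}\ge c_*e^\varphi$. So the integrand in (ii) is at most $g'(s)$, and (ii) follows from \eqref{g}. Finally, (iii) follows from Lemma \ref{wp} by induction on $j$, because $\lambda$, $F_j$, $b$ and \eqref{cut} depend continuously on the data and on the preceding cycle.
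\end{proof}

\subsection{Estimates near the moving end}
\begin{lemma}\label{near}
If $t^*$ is good, then up to time $t^*$,
\begin{gather}
-A-g(s)\le\varphi\le2/\mu+g(s),\qquad X(t,r_j)>Y,\label{phib}\\
0\le z-Z\le g(s),\qquad-\mu-C_2\tau s\le F\le(C_1+2)\mu+C_2\tau s\qquad\text{on the load.}\label{Fb}
\end{gather}
Every restart at a time $t_{j+1}\le t^*$ is well defined, preserves these bounds, and changes the state only where $s\le7\Delta$.
\end{lemma}
\begin{proof}
We argue by induction on $j$. Assume that the bounds hold at $t_j^+$ and that
\begin{equation}\label{Fj}
-\tfrac34\mu\le F_j\le C_1\mu .
\end{equation}
This is true for $j=0$.

\smallskip\noindent 1. \emph{Bounds on $\varphi$, $z$ and $X$.}
By \eqref{par} and \eqref{source},
\begin{equation}\label{phieq}
|\varphi_t-v^{-1}\varphi_{mm}|=|\Phi''/v-P(v)|\le g'(s).
\end{equation}
By \eqref{bc} and \eqref{Fj}, $-A\le\varphi(t,r_j)\le2/\mu$ for large $N$. The maximum principle and \eqref{barrier} give the bounds on $\varphi$. Integrating $z_t=P(v)\le g'(s)$ gives those on $z$.

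At time $t_j^+$ the buffer satisfies $|\varphi|\le1$ and $K\le\int v\,dm\le K+C$. Moreover,
\[
v(t)=v(t_j^+)\exp\Big(\varphi(t)-\varphi(t_j^+)+\int_{t_j}^tP(v)\Big).
\]
So the volume of the buffer stays above $Ke^{-A-2}=2Y$, whence $X(t,r_j)>Y$. The same formula and the bounds on the load give $|X|\le V$, where $V$ depends on $\tau$ and $N$ but not on $\eps$ or on the thin state.

\smallskip\noindent 2. \emph{Bounds on $F$.}
Since $X_t=\Psi_m$,
\[
\Big|\int_{t_j}^t\big(\varphi(t',r_j)-\varphi(t',c_j)\big)dt'\Big|=\Big|\int_{c_j}^{r_j}\big(X(t)-X(t_j^+)-(t-t_j)\Phi'\big)dm\Big|\le\eps(2V+C_0).
\]
For small $\eps$ we obtain
\begin{equation}\label{Fend}
\Big|F(t,c_j)-F_j\Big(1-\int_{t_j}^tB_j\Big)-\mu\int_{t_j}^t\Pi_j\Big|\le\frac\mu8 .
\end{equation}
In particular $-\mu\le F(t,c_j)\le(C_1+2)\mu$. Let $\tilde v=\widetilde X_m=e^{\Phi+Z}+t\Phi''$, which is bounded below for small $\tau_0$. On the load, $F_{mm}=v-\tilde v$ and
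\[
F_t=\log v-\Phi-z=aF_{mm}+(\log\tilde v-\Phi-z),\qquad a=\int_0^1\frac{d\theta}{\theta v+(1-\theta)\tilde v}.
\]
By step 1 and \eqref{g}, the term in parentheses is bounded by $C_2\tau$. This defines $C_2$. The maximum principle and \eqref{barrier} now give the bounds on $F$. We choose $\tau_0$ so that $C_2\tau\Delta/\mu=C_2\tau^2/M\le\frac14$.

\smallskip\noindent 3. \emph{The tail passes $x=Y$.}
Let $\theta=1/(32Y)$, $J_*=[c_j-2\theta\mu,c_j-\theta\mu]$ and $t'=t_{j+1}-\mu^2$. By \eqref{age} and \eqref{Fb}, $|F|\le C\mu$ on $[c_j-\mu,c_j]$. Since $X$ increases in $m$,
\[
X(t,c_j-\theta\mu)\le\frac1{\theta\mu}\int_{c_j-\theta\mu}^{c_j}X\,dm\le C .
\]
So $\int_{J_*}v\,dm\le C$. By Jensen's inequality, the mean of $\varphi$ over $J_*$ is at most $\log(C/\mu)$.

By \eqref{Fend}, $F(t',c_j)\le\mu/8$. Since $F_m\ge-2Y$, we get $F(t')\le\mu/4$ on $J_*$. For large $N$, the mean of $F(t_{j+1}^-)$ over $J_*$ is therefore at most
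\[
\mu/4+\mu^2\log(C/\mu)\le3\mu/8 .
\]
On the other hand, $F(t_{j+1}^-,c_j)\ge7\mu/8$ by \eqref{Fend}. Hence $F_m\ge(\mu/2)/(2\theta\mu)=8Y$ somewhere in $[0,c_j]$. Thus $X(t_{j+1}^-,c_j)>Y$, and $b$ exists.

\smallskip\noindent 4. \emph{The restart.}
At time $t_{j+1}^-$ we have $F_m\ge1$ on $[b,c_j]$. With \eqref{Fb}, \eqref{age} and \eqref{Fend}, this gives
\begin{equation}\label{Fatb}
-\mu-\tfrac14(3\mu+c_j-b)\le F(t_{j+1},b)\le\tfrac98\mu-(c_j-b).
\end{equation}
Hence $c_j-b\le4\mu$. By \eqref{age}, the restart acts only where $s\le7\Delta$. It preserves the bounds on $\varphi$, since $0\le\chi\le1$, and also those on $z$. Next,
\[
\int_b^{c_{j+1}}v^+\,dm\le C\eps e^{2/\mu}+C\mu\le1 .
\]
So after the restart $Y\le X\le Y+1$ and $1\le F_m\le2Y$ on $[b,c_{j+1}]$. By \eqref{Fatb} we then have $F\le\frac98\mu+10Y\mu\le C_1\mu$ on this interval, and
\[
F_{j+1}\ge F(t_{j+1},b)+(c_j-b)+\mu\ge-\tfrac34\mu .
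\]
Finally, $F+C_2\tau s$ increases on $[b,c_{j+1}]$, so the lower bound in \eqref{Fb} persists. This completes the induction.
\end{proof}

\subsection{Estimates in the settled gas}
The bound $\varphi\ge-A-\frac12$ is too weak to control the pressure. However, \eqref{Fb} shows that $\varphi$ is small on average in time, and this is enough.

\begin{lemma}\label{far}
If $t^*$ is good, then $|\varphi|\le C\tau$ on $\{s\ge d,\ t\le t^*\}$.
\end{lemma}
\begin{proof}
Let $h=\sqrt\mu$. For large $N$ we have $7\Delta<h<d/16$. The set $\{s\ge h\}$ lies in the load and is not touched by the restarts. On $D=\{s\ge2h,\ t\le t^*\}$ consider
\[
W(t,m)=\frac{F(t,m)-F(t-h,m)}h=\frac1h\int_{t-h}^t\varphi(t',m)\,dt' .
\]
We have $v(t)-v(t-h)=h(W_{mm}+\Phi'')$ and $\varphi=\log v-\Phi-z$. Therefore
\[
W_t-aW_{mm}=a\Phi''-\frac1h\int_{t-h}^tP(v)\,dt',\qquad a=\int_0^1\frac{d\theta}{\theta v(t)+(1-\theta)v(t-h)} .
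\]
By \eqref{boot}, the right-hand side is bounded by $\Lambda_1$ everywhere, and by $\Lambda_0$ where $s\ge2d$. So it is bounded by $g'(s)$. The parabolic boundary of the reflected set $D$ is $\{s=2h\}$. There \eqref{Fb} gives $|W|\le C\mu/h+C\tau$. The maximum principle yields
\[
|W|\le C\sqrt\mu+C\tau+g(s)\le C\tau\qquad\text{in }D .
\]

Now let $s(t,m)\ge d$ and $r=d/8$. The rectangle $[t-r,t]\times[m-2r,m+2r]$ lies in $\{s>d/2\}$, and $|F|\le C$ on it. Since $X$ is increasing, $X\le Y+C/r$ at the label $m+r$. Thus Lemma \ref{hold} applies on $[t-r,t]\times[m-r,m+r]$, with a constant that depends on $\tau$ but not on $N$ or $\eps$. It gives $|\varphi-W|\le C(\tau)h^{1/4}\le\tau$ for large $N$.
\end{proof}

\begin{lemma}\label{end}
If $\tau$ is good, then statement (i) of Lemma \ref{load} holds.
\end{lemma}
\begin{proof}
By \eqref{age}, $s\ge\tau/8\ge d$ on $[\frac34\tau,\tau]\times[0,\frac58M]$. On this rectangle we therefore have
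\[
|\varphi|+|z-Z|\le C\tau,\qquad C^{-1}\le v\le C,\qquad|\varphi_t-v^{-1}\varphi_{mm}|\le\Lambda_0 .
\]
The bound on $X(\tau)-X^0$ follows by integrating $v-e^{\Phi+Z}$. Take a cutoff $\eta$ on the reflected rectangle which vanishes on its parabolic boundary and equals $1$ for $t=\tau$, $|m|\le M/2$. We may assume that $|\eta_t|\le C/\tau$, $|\eta_{mm}|\le C$ and $\eta_m^2\le C\eta$. Multiplying the equation of $\varphi$ by $-\eta^2\varphi_{mm}$ gives
\[
\frac d{dt}\int\eta^2\varphi_m^2+C^{-1}\int\eta^2\varphi_{mm}^2\le C+\frac C\tau\int\eta\varphi_m^2 .
\]
Moreover,
\[
\int\eta\varphi_m^2=-\int\eta\varphi\varphi_{mm}+\frac12\int\eta_{mm}\varphi^2\le C\tau\|\eta\varphi_{mm}\|_{L^2}+C\tau^2 .
\]
Hence $\frac d{dt}\int\eta^2\varphi_m^2\le C$, and $\|\varphi(\tau)\|_{H^1(0,M/2)}^2\le C\tau$.
\end{proof}

\section{Evacuation of the initial gas}\label{secflush}
\begin{lemma}\label{flush}
Let $(\rho_0,u_0)$ be as in Theorem \ref{rough}. There is a constant $C_\flat$ with the following property. For every $\delta>0$, the system \eqref{ns} has a solution on $[0,T]$ with these data, in the class of Theorem \ref{rough}, such that
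\[
\rho\le C_\flat,\qquad\int_0^1\rho(1+|u|)\,dx\le\delta\qquad\text{for }T/4\le t\le T .
\]
It is smooth for $t\ge T/4$, and it is smooth for $t\geq0$ if the data are smooth.
\end{lemma}
\begin{proof}
We work in a frame that moves to the left with speed $U\ge1$, where $U^2\ge2\sup_{[1,\infty)}P$. Extend $\rho_0$ to $[-1,2]$, independently of $U$, so that it is positive and equals $1$ near the ends. Extend the relative velocity $u_0+U$ so that it vanishes near the ends and has $L^2$ norm $O(U)$. We take smooth extensions if the data are smooth. In mass coordinates this gives $v(0)$ and $\Psi_m(0)$ on an interval $[0,\ell]$, and we normalize $\Psi(0,\ell)=0$.

Attach a buffer $J=[\ell,\ell+\eps]$, $\eps\le1$, on which $\Psi(0)=0$ and $v(0)=1+K\beta$. Here $\beta\ge0$ is smooth, has integral one and is supported inside $J$. The constants $K$ and $\eps$ are unrelated to those of Section \ref{secload}. We solve \eqref{pot} with
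\[
\Psi_m(t,0)=0,\qquad\Psi(t,\ell+\eps)=-U^2t .
\]
In the original frame, $X(t,0)=-1-Ut$ and $u=\Psi_m-U$. Let $w=\Psi+U^2t$ and
\[
\mathcal E(t)=\frac12\int_0^{\ell+\eps}w_m^2\,dm+\int_0^\ell\Gamma(v)\,dm,\qquad\Gamma(v)=U^2v-\int_1^vP\ge\frac12U^2v .
\]
Then $\mathcal E(0)\le C_3U^2$, with $C_3$ independent of $U$, $K$ and $\eps$. We have $\frac d{dt}\frac12\int w_m^2=-\int v_tw_t$ and $w_t=v_t/v+U^2-P$. On $[0,\ell]$ this gives $v_tw_t\ge\Gamma(v)_t$. On $J$ it gives
\[
-v_tw_t\le\tfrac14vP^2+U^2vw_t,\qquad vw_t=\big(v(1-e^{-w})\big)_t+(U^2-P)\,v(1-e^{-w}).
\]
Since $w(0)=0$ on $J$, we conclude that
\begin{equation}\label{energy}
\mathcal E(t)\le\mathcal E(0)+U^2\int_Jv(1-e^{-w})\,dm+\int_0^t\!\!\int_J\Big(\tfrac14vP^2+U^2(U^2-P)\,v(1-e^{-w})\Big)dm\,dt' .
\end{equation}

Suppose that $\mathcal E\le C_3U^2+2$ up to a time $t\le T$, and let $C_U$ denote constants independent of $K$ and $\eps$. Then $|w|\le C_U$ everywhere and $|w|\le C_U\sqrt\eps$ on $J$. Since $z$ increases, $v\ge v(0)/C_U$. Hence $P(v)\le C_U$, and then $v\le C_Uv(0)$. For every $n$,
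\[
\int_JvP(v)^2\,dm\le C_Un\eps+C_U(K+1)\sup_{[n,\infty)}P^2 .
\]
As $P(\infty)=0$, the integrals in \eqref{energy} tend to zero as $\eps\to0$, for fixed $U$ and $K$. So for small $\eps$ the bound improves to $\mathcal E\le C_3U^2+1$, and the solution exists on $[0,T]$.

It follows that $\int_0^\ell v\,dm\le2C_3+2$. Choose $U$ with $UT/4\ge2C_3+2$. Then $X(t,\ell)\le-1$ for $t\ge T/4$. Next choose $K=C_U(UT+3)$. Then $X(t,\ell+\eps)\ge2$ on $[0,T]$, so the gas covers $[0,1]$. For $t\ge T/4$ the interval $[0,1]$ contains only buffer gas. Therefore $\rho\le C_U$ and $\int_0^1\rho(1+|u|)\,dx\le C_U\sqrt\eps$ there. The statements on smoothness follow from Lemma \ref{reg}, since the data on $J$ are smooth.
\end{proof}

\section{Exact controllability of the Navier--Stokes system}\label{secproof}
\subsection{Solutions that end on the target}
Let $T_1=\min\{1,T/2,T-T'\}$. In this subsection we relabel $[T-T_1,T]$ as $[0,T_1]$.

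Let $\mathfrak m(t,x)$ satisfy $\mathfrak m_x=\bar\rho$ and $\mathfrak m_t=-\bar\rho\bar u$. Extend it smoothly to $x\in\R$, with $\mathfrak m_x>0$, and with $\mathfrak m_x=1$ for large $|x|$. Let $\bar X(t,\cdot)$ be its inverse, and define
\[
\bar v=\bar X_m,\qquad\bar\Psi_m=\bar X_t,\qquad\bar z=\log\bar v-\bar\Psi,\qquad R=\bar z_t-P(\bar v).
\]
The momentum equation says that $R_m=0$ where $\bar X\in[0,1]$. After adding a function of $t$ to $\bar\Psi$, we have $R=0$ there. Fix bounded open intervals $I_0\Subset I$ with $\bar X(t,I_0)\supset[-1,2]$ for all $t$, and fix $\alpha\in I_0$.

The next lemma says that any small error $q$ in $\Psi$ can be absorbed, provided that we may adjust $z$ and add a smoother function to $\Psi$.

\begin{lemma}\label{final}
There are $\delta,C_*>0$ and a smooth function $\widetilde R$ with the following property. For each $q$ with $\|q\|_{H^1(I)}\le\delta$, the system \eqref{pot}, with $z_t=P(v)+\widetilde R$, has a solution $(\Psi^q,z^q)$ on $[0,T_1]\times I$, with position $X^q$, such that:
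\begin{enumerate}
\item[(i)] $(\Psi^q,z^q,X^q)=(\bar\Psi,\bar z,\bar X)$ at $t=T_1$;
\item[(ii)] $X^q(t,I_0)\supset[-\frac12,\frac32]$, and $\widetilde R=0$ wherever $X^q\in[0,1]$;
\item[(iii)] $\|\Psi^q(0)-q\|_{H^2(I)}+\|z^q(0)\|_{W^{1,2}(I)}+\|z^q(0)\|_{L^\infty(I)}+|X^q(0,\alpha)|\le C_*$;
\item[(iv)] the map $q\mapsto(\Psi^q(0),z^q(0),X^q(0,\alpha))$ is continuous into $H^1(I)\times C(\bar I)\times\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\omega=T_1-t$, $a=1/\bar v$, and
\[
G(y)=P(\bar ve^y)-P(\bar v),\qquad H(y)=a(e^{-y}-1)\bar\Psi_{mm}-G(y),\qquad k_1=H'(0),\quad k_2=G'(0).
\]
All of these also depend smoothly on $(t,m)$. Let $\Theta$, $\mathcal X$, $\mathcal V$, $\mathcal L$ and $\mathcal S$ be given by Lemma \ref{inverse} for these coefficients. For small $r>0$ define
\[
\lambda(t)=re^{-1/\omega},\qquad f_0=R\,\chi\Big(\frac{\operatorname{dist}(\bar X,[0,1])}{\lambda(t)}-1\Big),\qquad\widetilde R=R-f_0 .
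\]
The function $R$ vanishes to infinite order where $\bar X\in[0,1]$. Hence $f_0$ is smooth up to $t=T_1$, and $|f_0|+|\partial_mf_0|\le C_n\lambda^n$ for every $n$. Since $\Theta\le e^{C/\omega}$, we get $\Theta|f_0|+|\partial_mf_0|\le Cr^2$.

Write $\Psi=\bar\Psi+\phi$, $z=\bar z+\zeta$ and $y=\phi+\zeta$. The system becomes
\[
\phi_t=ae^{-y}\phi_{mm}+H(y)+f_0,\qquad\zeta_t=G(y)-f_0 .
\]
For small $\phi\in\mathcal X$, let $\zeta$ be the solution of the second equation with $\zeta(T_1)=0$. Then $\zeta=\mathcal V(k_2\phi+G(y)-k_2y-f_0)$, and the first equation reads
\[
\mathcal L\phi=\mathcal N(\phi):=a(e^{-y}-1)\phi_{mm}+(H(y)-k_1y)+k_1\mathcal V(G(y)-k_2y)+f_0-k_1\mathcal Vf_0 .
\]
By Gronwall's lemma, $|\zeta|\le C\int_t^{T_1}(|\phi|+|f_0|)$ and $|\zeta-\zeta'|\le C\int_t^{T_1}|\phi-\phi'|$. Since $\Theta$ increases in time, \eqref{embed} yields
\[
\|\omega^{-2}y\|_{L^\infty}+\|\Theta y\|_{L^2}\le C(\|\phi\|_{\mathcal X}+r^2).
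\]
The same norms of $y-y'$ are bounded by $C\|\phi-\phi'\|_{\mathcal X}$. Therefore $\|\Theta\mathcal N(0)\|_{L^2}\le Cr^2$ and
\[
\|\Theta(\mathcal N(\phi)-\mathcal N(\phi'))\|_{L^2}\le C(\|\phi\|_{\mathcal X}+\|\phi'\|_{\mathcal X}+r^2)\|\phi-\phi'\|_{\mathcal X}.
\]
Take $\delta=r^2$ with $r$ small. Then $\phi\mapsto\mathcal S(q,\mathcal N(\phi))$ is a contraction on a ball of radius $Cr^2$ in $\mathcal X$, and its fixed point is Lipschitz in $q$.

Set $X^q=\bar X-\int_t^{T_1}\phi_m\,dt'$. Then $X^q_t=\Psi^q_m$ and $X^q_m=v$, and (i) and (iv) hold. By \eqref{embed},
\[
|X^q-\bar X|\le Cr^2e^{-1/\omega}\le\lambda(t).
\]
This gives (ii), because $\widetilde R=0$ where $\operatorname{dist}(\bar X,[0,1])\le\lambda$. Finally, (iii) follows from \eqref{trace} and from the equation for $\zeta$, differentiated in $m$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{rough}}
1. \emph{Choice of the parameters.}
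Translate the labels so that $\inf I\ge2+(C_*+5)e^{C_*+1}$, and put $M=2\sup I+2$. By extension, cutoff and mollification we obtain a linear operator $\mathcal J$, bounded from $H^1(I)$ into every $C^k(\R)$, whose values are supported in $I+(-1,1)$ and which satisfies
\[
\|\mathcal J\psi-\psi\|_{H^1(I)}\le\delta/2\qquad\text{whenever }\|\psi\|_{H^2(I)}\le C_* .
\]
Let $\mathcal K$ be the set of $(\psi,\xi,(z_j)_j)$ such that
\[
\|\psi\|_{H^2(I)}\le C_*,\qquad|\xi|\le C_*+1,\qquad\|z_j\|_{C([c_{j-1},r_j])}\le C_*+1 .
\]
It is closed and convex in $H^1(I)\times\R\times\prod_jC([c_{j-1},r_j])$. To a point of $\mathcal K$ we associate
\[
\Phi=\mathcal J\psi,\qquad x_*=\xi-\int_0^\alpha e^{\Phi+Z},\qquad\text{so that }X^0(\alpha)=\xi .
\]
Our choice of $\inf I$ ensures that $x_*\le-3$. So these data are admissible for some $C_0\ge\max\{C_\flat,C_*+2\}$ which does not depend on $\tau$, $N$ or $\eps$. With $C$ from Lemma \ref{load}, fix $\tau\le\min\{\tau_0,T/4\}$ such that $C\sqrt\tau\le\delta/2$ and $C\tau\le1$. That lemma then provides $N$ and $\eps$.

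Let $T_0=T-T_1-\tau\ge T/4$. On $[0,T_0]$ we use Lemma \ref{flush} to reach a thin state, which is fixed from now on. On $[T_0,T_0+\tau]$ we shall use Lemma \ref{load}, and on $[T-T_1,T]$ Lemma \ref{final}, each with its own origin of time. It remains to match the last two pieces.

\smallskip\noindent 2. \emph{The fixed point.}
Given a point of $\mathcal K$, let $(\Psi,z,X)$ be the solution of Lemma \ref{load}, and put $q=\Psi(\tau)|_I-\psi$. By Lemma \ref{load}(i), $\|q\|_{H^1(I)}\le\delta$, so Lemma \ref{final} applies. Let $\chi_I\in C_c^\infty(I)$ satisfy $0\le\chi_I\le1$ and $\chi_I=1$ on $I_0$. Solve the equation
\begin{equation}\label{back}
\hat z_t=P(e^{\Psi+\hat z}),\qquad\hat z(\tau)=\chi_Iz^q(0),
\end{equation}
backward in time. By Lemma \ref{load}(ii), for $m\le r_j$ its solution exists on $[t_j,\tau]$ and satisfies $|\hat z|\le C_*+1$. Define
\[
\psi'=\Psi^q(0)-q,\qquad\xi'=X^q(0,\alpha)-\big(X(\tau,\alpha)-\xi\big),\qquad z_j'=\hat z(t_j)|_{[c_{j-1},r_j]} .
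\]
By Lemmas \ref{final}(iii) and \ref{load}(i), this maps $\mathcal K$ into itself. The map is continuous by Lemmas \ref{load}(iii) and \ref{final}(iv). Differentiating \eqref{back} in $m$ shows that the $z_j'$ are bounded in $H^1$, and $\psi'$ is bounded in $H^2$. So the range is relatively compact, and Schauder's theorem gives a fixed point.

At the fixed point, $\Psi(\tau)=\psi+q=\Psi^q(0)$ on $I$, and $X(\tau,\alpha)=X^q(0,\alpha)$. For $m\in(c_{j-1},c_j]$, the functions $z$ and $\hat z$ solve the same ordinary differential equation on $[t_j,\tau]$ and agree at $t_j$. Hence $z=\hat z$ on the load, and $z(\tau)=z^q(0)$ on $I_0$. Thus $v$, $\Psi_m$ and $X$ all match on $I_0$. By Lemma \ref{final}(i) and (ii), the three pieces form a solution of \eqref{ns} in $[0,T]\times[0,1]$ which satisfies \eqref{goal}.

\smallskip\noindent 3. \emph{Smoothness.}
We claim that for every $k\geq1$, $\Psi\in C_tH^k_{\loc}(0,r_j)$ in each cycle and $\Psi^q\in C_tH^k_{\loc}(I)$. This holds for $k=1$. Assume it for some $k$. The equation for $z^q$, solved backward from $\bar z(T_1)$, gives $z^q(0)\in H^k_{\loc}(I)$. Then \eqref{back} gives $\hat z(t_j)\in H^k_{\loc}(0,r_j)$.

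At the fixed point, the function $\check z$ in \eqref{cut} equals $\hat z(t_{j+1})$, and $z_0$ in \eqref{start} equals $\hat z(0)$. So the initial value of $z$ in each cycle belongs to $H^k_{\loc}$. The initial value of $\Psi$ in the first cycle is smooth. The restart \eqref{cut} preserves $H^{k+1}_{\loc}$, since $\Phi$ is smooth and $b+\eps/2<r_j$. Finally, $\Psi^q(0)=\Psi(\tau)$ on $I$. Applying Lemma \ref{reg} to the cycles in turn, and then to $\Psi^q$, we obtain the claim for $k+1$.

The particles lying in $[0,1]$ stay away from the ends of the label intervals. So $(\rho,u)$ is smooth on each of the finitely many closed time intervals that make up $[T_0,T]$. At the junction times the states agree, and \eqref{ns} expresses all time derivatives through space derivatives. Together with Lemma \ref{flush}, this shows that the solution is smooth for $t\ge T/4$, and for $t\ge0$ if the data are smooth. Both theorems are proved.\qed

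\section{Appendix}
\begin{proof}[Proof of Lemma \ref{reg}]
We prove by induction that $\Psi\in C_tH^{k+1}_{\loc}\cap L^2_tH^{k+2}_{\loc}$. The case $k=0$ holds by definition. Assume the statement for $k-1$. The equation for $z$ gives $z\in L^\infty_tH^k_{\loc}$. So $a=1/v$ and $P(v)$ belong to the same space. For a cutoff $\eta(m)$, the function $w=\eta\,\partial_m^{k-1}\Psi$ lies in $\W$ and solves $w_t-aw_{mm}=f$. Here $f\in L^2_tH^1_m$, by Leibniz's rule and because $H^1$ is an algebra. Differentiate in $m$, apply \eqref{lin}, and use
\[
\|a_mw_{mm}\|_{L^2}\le C\|a_m\|_{L^2}\|w_{mm}\|_{L^2}^{1/2}\|w_{mmm}\|_{L^2}^{1/2}.
\]
This bounds $w_m$ in $\W$. To justify the computation, extend $a$ and $f$ to $\R$, mollify $a$, and pass to the limit using uniqueness in $\W$.
\end{proof}

Let $Q=(0,T_1)\times I$ and $\omega=T_1-t$. Let $a>0$, $k_1$ and $k_2$ be smooth on $\bar Q$. We write $\mathcal Vf$ for the solution of $\zeta_t-k_2\zeta=f$ with $\zeta(T_1)=0$, and we put
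\[
\mathcal L=\mathcal L_0-\mathcal M,\qquad\mathcal L_0=\partial_t-a\partial_m^2,\qquad\mathcal M\phi=k_1\phi+k_1\mathcal V(k_2\phi).
\]
Given a weight $\Theta$, let $\mathcal X$ be the space with norm
\[
\|\phi\|_{\mathcal X}=\|\Theta\phi\|_{L^2(Q)}+\|\omega^2\Theta\phi_t\|_{L^2(Q)}+\|\omega^2\Theta\phi_{mm}\|_{L^2(Q)} .
\]
If $\Theta\ge e^{2/\omega}$, then
\begin{equation}\label{embed}
\|e^{1/\omega}\phi\|_{\W}+\sup_te^{1/\omega}\|\phi(t)\|_{H^1}\le C\|\phi\|_{\mathcal X}.
\end{equation}
The Carleman estimate and the duality argument below are those of Fursikov and Imanuvilov \cite{FI}. We give the details because of the memory term $\mathcal V$ and because of \eqref{trace}.

\begin{lemma}\label{inverse}
There are a weight $\Theta$, increasing in $t$ and satisfying $e^{2/\omega}\le\Theta\le e^{C/\omega}$, and a linear operator $\mathcal S$, such that $\phi=\mathcal S(q,f)$ solves $\mathcal L\phi=f$ in $Q$ and
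\begin{equation}\label{trace}
\|\phi\|_{\mathcal X}+\|\phi(0)-q\|_{H^2(I)}\le C\big(\|q\|_{H^1(I)}+\|\Theta f\|_{L^2(Q)}\big).
\end{equation}
\end{lemma}
\begin{proof}
Extend the coefficients smoothly to $Q'=(-1,T_1)\times I'$, where $I\Subset I'$, keeping $a$ bounded below. Let
\[
\Theta=e^\Omega,\qquad\Omega=\frac\sigma\omega\big(1+e^{n\sup I'}-e^{nm}\big),\qquad\kappa=-\Omega_m=\frac{\sigma n}{\omega}e^{nm}.
\]
Here $n\geq1$ is fixed so that $4na^2+2aa_m\ge1$, and $\sigma\ge2$ will be large.

\smallskip\noindent 1. \emph{Carleman estimate.}
For $\vartheta\in C_c^\infty(Q')$ put $w=\Theta^{-1}\vartheta$. Then $\Theta^{-1}(\vartheta_t+(a\vartheta_m)_m)=S_1w+S_2w$, where
\[
S_1w=(aw_m)_m+Vw,\quad S_2w=w_t+\beta w_m+\tfrac12\beta_mw,\quad V=a\kappa^2+\Omega_t,\quad\beta=-2a\kappa .
\]
Integration by parts gives
\[
2\iint S_1w\,S_2w=\iint(a_t+a_m\beta-2a\beta_m)w_m^2+\iint\big(\tfrac12(a\beta_{mm})_m-V_t-\beta V_m\big)w^2 .
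\]
The coefficient of $w_m^2$ equals $(4na^2+2aa_m)\kappa+O(1)$. The coefficient of $w^2$ equals $(4na^2+2aa_m)\kappa^3+O(\sigma^2\omega^{-3})$. For large $\sigma$ the errors and the lower order terms of $\mathcal L_0^*$ are absorbed, and we obtain
\[
\sigma^3\|\Theta^{-1}\vartheta\|_{L^2}^2\le C\|\Theta^{-1}\mathcal L_0^*\vartheta\|_{L^2}^2 .
\]

\smallskip\noindent 2. \emph{A right inverse with free initial value.}
Since $\Theta$ increases in $t$, the operator $\mathcal M$ is bounded on $\mathcal Y=L^2(Q';\Theta^2)$, uniformly in $\sigma$. So its adjoint is bounded on $L^2(Q';\Theta^{-2})$, uniformly in $\sigma$. We may therefore fix $\sigma$ such that $\|\Theta^{-1}\vartheta\|_{L^2}\le\|\Theta^{-1}\mathcal L^*\vartheta\|_{L^2}$. Applying the Riesz theorem to the functional $\mathcal L^*\vartheta\mapsto\iint f\vartheta$, we obtain a bounded linear operator $\mathcal R$ on $\mathcal Y$ with $\mathcal L\mathcal Rf=f$ in $Q'$.

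On parabolic cylinders whose radius is a small multiple of $\omega$, the weight $\Theta$ varies by a bounded factor. We sum the scaled interior $L^2$ estimates for $\mathcal L_0$ over such cylinders. This gives $\|\mathcal Rf\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$, and the same bound on $(-\frac12,T_1)\times I''$ for any $I''\Subset I'$.

\smallskip\noindent 3. \emph{The initial value.}
Extend $q$ linearly to $H^1_0(I')$, and extend $f$ by zero. Let $\phi^0\in\W$ solve $\mathcal L_0\phi^0=f$ on $(0,T_1)\times I'$, with $\phi^0(0)=q$ and zero boundary values. Let $\eta(t)$ be smooth, equal to $1$ for $t\le T_1/3$ and to $0$ for $t\ge2T_1/3$. Put
\[
f^1=f-\mathcal L(\eta\phi^0)=(1-\eta)f-\eta'\phi^0+\mathcal M(\eta\phi^0)\quad\text{for }t>0,\qquad f^1=0\quad\text{for }t<0 .
\]
Then $\|f^1\|_{\mathcal Y}$ is bounded by the right-hand side of \eqref{trace}. We define $\mathcal S(q,f)=\eta\phi^0+\phi^1$, where $\phi^1=\mathcal Rf^1$. This function solves $\mathcal L\phi=f$ in $Q$ and obeys the required bound in $\mathcal X$.

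For $t<T_1/3$ we have $\mathcal L_0\phi^1=\mathbf 1_{t>0}\mathcal M(\eta\phi^0)+\mathcal M\phi^1$. By step 2, the right-hand side has an $m$-derivative in $L^2_{\loc}$. Interior regularity for $\phi^1_m$ then bounds $\phi^1(0)=\phi(0)-q$ in $H^2(I)$. This proves \eqref{trace}.
\end{proof}

\end{document}
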